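# Dedekind's conjecture for quintic extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that ζ_K(s)/ζ_F(s) is entire for every quintic extension K/F of number fields. More generally, we prove Artin's holomorphy conjecture for the irreducible four-dimensional representations of A₅ and S₅ and all their twists by Hecke characters, over every number field and with no local conditions. The proof uses a Fourier coefficient of an Eisenstein series on E₈.

## 1. Introduction

Kim and Shahidi [KS] proved that L(s, π × Ad π)/L(s, π) is entire for non-monomial cusp forms π on GL₂. They did so by finding this quotient in an Eisenstein series on G₂. The classical problem of this kind is Dedekind's conjecture, a case of Artin's conjecture: ζ_K(s)/ζ_F(s) should be entire for every extension K/F of number fields.

**Previous results.** Dedekind's conjecture is known when K/F is normal (Aramata, Brauer [Br]) and when its Galois closure is solvable (Uchida [U], van der Waall [vW]). The first open degree is five.

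Some non-solvable quintic cases follow from the modularity of odd icosahedral representations [KW, PS] together with functoriality; see Kim [Ki] and Calegari [Cal]. Up to solvable base change, that method needs F to be totally real and every complex conjugation to have cycle type (2,2). To my knowledge, the conjecture was not known for any totally real non-solvable quintic field.

The recent progress on Artin's conjecture in [Ga, Wa] concerns solvable groups. For F = ℚ, the zero-free half-plane of [O] excludes poles with Re s > 7/8.

**Theorem 1.** *Let F be a number field and K/F a quintic extension whose Galois closure has group A₅ or S₅. Let ρ be the four-dimensional Artin representation defined by Ind_K^F 1 = 1 ⊕ ρ. For every unitary Hecke character χ of F, the completed L-function*

$$L(s,\rho\otimes\chi)=L(s,\chi\circ N_{K/F})/L(s,\chi)$$

*is entire.*

**Corollary 2.** *The quotient ζ_K/ζ_F is entire if [K:F] ≤ 5, and also if K lies in an A₅-extension of F.*

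The first assertion follows from Theorem 1 and the solvable case. For the second, a permutation character of A₅ is a sum of copies of 1, 3+3′, 4 and 5. The characters 3+3′ and 5 are induced from nontrivial linear characters, and Theorem 1 covers 4.

We do not prove that ρ is automorphic. We also do not treat the two- and three-dimensional icosahedral representations, or the five-dimensional representations of S₅.

**Method.** Jiang and Rallis [JR] found ζ_K/ζ_F, for cubic K, in a Fourier coefficient of an Eisenstein series on G₂. Wright and Yukie [WY] parametrized quintic extensions by a prehomogeneous space that occurs in E₈. Ginzburg and Hundley [GH] proposed the corresponding Eisenstein series on E₈ for the related adjoint L-function of GL₅.

Two obstacles stand in the way of using that series. The first is an unramified integral over a 104-dimensional unipotent group. In §3 we show that it is a polynomial whose roots are forced by its leading coefficient and by a bound on the poles of an intertwining operator. Its linear coefficient counts points on a del Pezzo surface.

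The second is holomorphy of the Eisenstein series for arbitrary sections, including at archimedean places. This is proved in §4. Compare Hegde [He], who describes the unramified poles by the same SL₂-strings, and Halawi–Segal [HS].

## 2. The group and the character

Let G be the Chevalley group of type E₈, with Borel subgroup B = TU and root system Φ. Weyl group elements are represented in G(ℤ). The longest element w₀ acts as −1.

The *level* of a root is its coefficient of α₅ in Bourbaki's numbering. This defines a grading 𝔤 = ⊕𝔤_k and a maximal parabolic P = MN, with M_der = SL₅ × SL₄ and dim N = 104. Let ω and λ be the fundamental weight and coweight at α₅. Then

$$\delta_P=|\omega|^{11},\qquad \langle\omega,\lambda\rangle=20 .$$

Let Δ_M be the set of simple roots of M, and ρ_M its half-sum of positive roots. The table gives each 𝔤_k, up to duals of the factors, and its decomposition ⊕Sym^j under a principal SL₂ of M.

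| k | 𝔤_k | values of j |
|---|---|---|
| 1 | Λ²5 ⊗ 4 | 9, 7, 5, 5, 3, 3, 1 |
| 2 | 5 ⊗ Λ²4 | 8, 6, 4, 4, 2, 0 |
| 3 | 5 ⊗ 4 | 7, 5, 3, 1 |
| 4 | Λ²5 | 6, 2 |
| 5 | 4 | 3 |

We call these twenty pairs (k,j) *strings*. A string accounts for j+1 roots β of level k, with ⟨ρ_M, β^∨⟩ = −j/2, …, j/2. From the table,

$$\sum k=44,\qquad \sum\Big(1+\frac j2\Big)=62,\qquad \frac{1+j/2}{k}\ge\frac12 .\tag{1}$$

Equality holds in the last relation exactly for (2,0), (3,1), (4,2) and (5,3).

Call x ∈ 𝔤₋₁ *generic* if it lies in the open M-orbit. We use the following standard facts [Car, Ch. 5 and §13.1].

- A generic x lies in the distinguished nilpotent orbit E₈(a₇). This orbit has dimension 208 and is the Richardson orbit of P.
- There is an 𝔰𝔩₂-triple (e, 2λ, x).
- Z_G(x) lies in the opposite parabolic P⁻, and Z_M(x) has order 120.

The Killing form makes x a linear form on 𝔤₁. It therefore defines a homomorphism ℓ: N → 𝔤₁ → 𝔾_a. It also defines a linear map from Λ²5 to a four-dimensional space. Let Y_x ⊂ Gr(2,5) be the zero locus of this map.

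For generic x the map is surjective, and Y_x is a smooth quintic del Pezzo surface spanning a ℙ⁵. Over an algebraic closure such a surface is unique and has automorphism group S₅. This group permutes its five conic classes, which form a basis of Pic ⊗ ℚ [Do, §8.5].

**Lemma 3.** *There is a generic x ∈ 𝔤₋₁(F) such that, for almost all finite places v, with residue field 𝔽_q,*

$$\#Y_x(\mathbb F_q)=q^2+(1+\operatorname{tr}\rho(\mathrm{Frob}_v))\,q+1 .$$

*Proof.* Take any generic x₀ ∈ 𝔤₋₁(F). We claim that Z_M(x₀) → Aut(Y_{x₀}) is injective.

Let m be in the kernel, and let g ∈ GL₅ lift its image in PGL₅. Then g is semisimple. The components of its fixed locus in Gr(2,5) are of the form Gr(2,V) or ℙ(V) × ℙ(V′), for eigenspaces V, V′. Suppose g is not scalar. Each component then spans at most a ℙ⁵, with equality only for Gr(2,4) and ℙ¹ × ℙ². The component containing Y_{x₀} would thus have dimension greater than two and lie in Gr(2,5) ∩ ℙ⁵ = Y_{x₀}. This is impossible, so g is scalar.

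Since m fixes the surjection x₀, its image in PGL₄ is also trivial. Hence m ∈ λ(𝔾_m), and so m = 1.

Both groups have order 120, so the map is an isomorphism. Since H¹(F,M) = 1, every F-form of Y_{x₀} is Y_x for some generic x ∈ 𝔤₋₁(F). Choose the twist of the split surface by the homomorphism Gal(F̄/F) → S₅ defining K. Its Picard representation is 1 ⊕ ρ, and Weil's point count for rational surfaces gives the formula. ∎

Fix this x.

**Lemma 4.** *Let κ be F, a completion of F, or the residue field at a place outside a certain finite set. If g ∈ G(κ) is not in Pw₀N, then ℓ maps (N ∩ g⁻¹Pg)(κ) onto κ.*

*Proof.* Put Q = g⁻¹Pg. By the Bruhat decomposition, N ∩ Q is P(κ)-conjugate to a product of root groups, and ℓ is linear on each conjugated root group. So it suffices to show that if x annihilates 𝔫 ∩ 𝔮, then Q is opposite to P. The locus where this fails is constructible, so we may work over an algebraically closed field of characteristic zero.

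If x ∈ (𝔫 ∩ 𝔮)^⊥ = 𝔭 + 𝔫_Q, then 𝔫_Q meets x + 𝔭. We have x + 𝔭 = Ad(N)(x + 𝔤^e) by [GG, Lemma 2.1]. The Slodowy slice x + 𝔤^e meets the closure of G·x only in x, and 𝔫_Q lies in that closure. After conjugating Q by an element of N, we may therefore assume x ∈ 𝔫_Q.

Write Q = hP⁻h⁻¹. The P⁻-orbits of x and Ad(h⁻¹)x in 𝔫⁻ both have dimension at least 144 − 40 = 104. Both are therefore the dense orbit. Thus h ∈ Z_G(x)P⁻ = P⁻, and Q = P⁻. ∎

Fix a nontrivial character ψ of 𝔸/F and put θ = ψ∘ℓ.

## 3. The unramified integral

In this section v is a finite place outside a sufficiently large finite set. Write 𝒪, ϖ and 𝔽_q for its integers, a uniformizer and its residue field. The character ψ_v has conductor 𝒪, and N(𝒪) has volume 1.

For z = q^{−s}, let I(z) be the space of smooth functions on G(F_v) with

$$f(pg)=(q^{-11/2}z)^{\operatorname{ord}\omega(p)}f(g)\qquad(p\in P(F_v)).$$

We identify these spaces by restriction to G(𝒪). Let f° be the spherical vector with f°(1) = 1. For small |z| define

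$$\Lambda_z(f)=\int_{N(F_v)}f(w_0n)\,\theta(n)^{-1}dn,\qquad J(z)=\Lambda_z(f^\circ).$$

Taking products over the strings, put

$$D(z)=\prod(1-q^{-1-j/2}z^k),\qquad D_+(z)=\prod(1-q^{j/2}z^k).$$

**Proposition 5.** *We have J(z) = D(z)/H_v(q^{−1/2}z), where H_v ∈ ℚ[X] has degree four, divides (1−X²)(1−X³)(1−X⁴)(1−X⁵), and satisfies*

$$H_v(X)=1-\operatorname{tr}\rho(\mathrm{Frob}_v)\,X+O(X^2).$$

Presumably H_v(X) = det(1 − Xρ(Frob_v)), but we will not need this.

*Proof.* Let 𝓜(z): I(z) → I(1/z) be the intertwining operator 𝓜(z)f(g) = ∫_N f(w₀ng) dn. It is rational in z.

Write w₀n ∈ pG(𝒪) with p ∈ P(F_v), and put d(n) = ord ω(p). The Gindikin–Karpelevich formula, telescoped along the strings, says that 𝓜(z)f° = (D/D₊)f°. Equivalently,

$$\sum_{n\in N(F_v)/N(\mathcal O)}(q^{-11/2}z)^{d(n)}=\frac{D(z)}{D_+(z)} .\tag{2}$$

In particular d(n) ≥ 0, with equality only on N(𝒪). So J is a power series with J(0) = 1.

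**Step 1: J is a polynomial.** By Lemma 4, θ is nontrivial on the stabilizer in N of every point of P\G outside the open cell. By [BZ1, §6], the sections over the complement of the open cell have no (N,θ)-coinvariants. This also holds with coefficients in ℂ[z, z⁻¹].

Consequently, averaging a section against θ⁻¹ over a large compact open subgroup of N gives a section supported in the open cell. So Λ_z(f) is a Laurent polynomial in z, and Λ_z spans Hom_N(I(z), θ). In particular J ∈ ℂ[z].

**Step 2: a functional equation.** The vectors in I(z) fixed by the kernel of G(𝒪) → G(𝔽_q) form the space ℂ[P(𝔽_q)\G(𝔽_q)]. Let θ̄ be the character n ↦ ψ_v(ϖ⁻¹ℓ(n)) of N(𝔽_q).

By Lemma 4, the θ̄-eigenspace in this space is a line. It is spanned by a vector ξ supported on Pw₀N(𝒪), with ξ(w₀) = 1. Thus 𝓜(z)ξ = m(z)ξ for a rational function m.

Let ξ′ be the right translate of ξ by a = λ(ϖ⁻¹). The substitution n ↦ ana⁻¹ gives

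$$\Lambda_z(\xi')=q^{220}(q^{-11/2}z)^{20}=q^{110}z^{20}.$$

By Step 1, Λ_{1/z}∘𝓜(z) is a multiple of Λ_z. Evaluating on ξ′ and on f° gives

$$D_+(z)\,m(z)=D(z)\,\frac{z^{40}J(1/z)}{J(z)} .\tag{3}$$

**Step 3: J has degree 40 and leading coefficient ±q⁻⁶⁰.** By (3), it suffices to show that m(0) = ±q⁻⁶⁰. At z = 0 only N(𝒪) contributes to 𝓜(z)ξ on G(𝒪). Hence

$$m(0)\,\xi=q^{-120}\,T_{w_0}\xi,\qquad T_{w_0}f(g)=\sum_{u\in U(\mathbb F_q)}f(w_0ug).$$

Since the θ̄-eigenspace is a line, ξ lies in a single irreducible constituent τ of ℂ[P(𝔽_q)\G(𝔽_q)]. This is a unipotent principal series representation. Let a_τ and A_τ be the lowest and highest exponents of q in its generic degree. We use three known results.

1. T_{w₀}² acts on the τ-isotypic part of ℂ[B(𝔽_q)\G(𝔽_q)] by q^{240−a_τ−A_τ} [Lu1, §§5.11–5.12].
2. In large characteristic, if τ occurs in a generalized Gelfand–Graev representation attached to a nilpotent orbit O, then dim O ≤ 2A_τ. This is part of Lusztig's wave front theorem [Lu2, Theorem 11.2]; see also [Ta].
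3. In type E₈, the only family with A = 104 is that of φ_{4480,16}, and it has a = 16 [Car, Ch. 13].

The representation of G(𝔽_q) induced from θ̄ is a generalized Gelfand–Graev representation for E₈(a₇). It contains τ, so A_τ ≥ 104. On the other hand, dim τ ≤ #(P\G)(𝔽_q) = O(q¹⁰⁴). There are only finitely many generic degrees and q is large, so A_τ ≤ 104.

Thus a_τ + A_τ = 120, and m(0)² = q⁻¹²⁰.

**Step 4: 𝓜(z) is holomorphic for |z| > 1.** Suppose it has a pole at z = q^{−s} with Re s < 0. Its leading Laurent coefficient, followed by evaluation at 1, is a nonzero M-map from the normalized Jacquet module r_P I(z) to the character |ω|^{−s}. This map kills the sections supported in the open cell, because for them the integral at g = 1 is a Laurent polynomial.

By the geometric lemma [BZ2], the torus exponents of the remaining quotient of r_P I(z) are w(sω − ρ_M), where wΔ_M > 0 and wω ≠ −ω. For these w we have ⟨wω, λ⟩ > −20 and ⟨wρ_M, λ⟩ ≥ 0. Therefore

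$$\operatorname{Re}\langle w(s\omega-\rho_M),\lambda\rangle<-20\operatorname{Re}s=\operatorname{Re}\langle-s\omega,\lambda\rangle .$$

So no constituent of that quotient has the central character of |ω|^{−s}. This is a contradiction.

**Step 5: the roots of J.** For |y| > 1 put

$$\delta_y=\operatorname{ord}_yD,\qquad n_y=\max(0,\ \operatorname{ord}_yJ-\operatorname{ord}_{1/y}J).$$

Equation (3) and Step 4 give n_y ≤ δ_y. By Step 3, Σn_y ≤ 40, and the roots of J have product of modulus q⁶⁰. By (1), D has 44 roots, each of modulus at least q^{1/2}, with product of modulus q⁶². Therefore

$$60\le\sum_y n_y\log_q|y|=62-\sum_y(\delta_y-n_y)\log_q|y|\le62-\tfrac12\Big(44-\sum_y n_y\Big)\le60 .$$

Equality holds throughout. Thus Σn_y = 40, so J divides D. Moreover, the four roots of D/J have modulus q^{1/2}. Put X = q^{−1/2}z and H_v(X) = D/J. By the equality cases in (1), H_v divides (1−X²)(1−X³)(1−X⁴)(1−X⁵).

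Conjugation by λ(u), for u ∈ 𝒪^×, preserves d and multiplies ℓ by u. So the sum of θ⁻¹ over the cosets with a given value of d is Galois invariant, hence rational. It follows that J ∈ ℚ[X]. Also D ∈ ℚ[X], since j ≡ k mod 2 for every string. Hence H_v ∈ ℚ[X].

**Step 6: the linear coefficient.** Put

$$\mathsf g=\#\mathrm{Gr}(2,5)(\mathbb F_q)=1+q+2q^2+2q^3+2q^4+q^5+q^6 .$$

Expanding (2) shows that exactly (q⁴−1)𝗀 cosets have d(n) = 1.

A calculation in SL₂ shows that d(n) = 1 for n = h·u_{α₅}(t/ϖ)·h⁻¹, where h ∈ M(𝒪), t ∈ 𝒪^× and u_{α₅} is the root subgroup. The images of these elements in ϖ⁻¹𝔤₁(𝒪)/𝔤₁(𝒪) are all the nonzero tensors (v₁∧v₂) ⊗ v₃. There are (q⁴−1)𝗀 such tensors, so they parametrize the cosets with d = 1.

Fix the plane spanned by v₁ and v₂. The sum of θ⁻¹ over v₃ ≠ 0 is q⁴ − 1 if the plane lies on Y_x, and −1 otherwise. By Lemma 3,

$$J'(0)=q^{-11/2}\big(q^4\,\#Y_x(\mathbb F_q)-\mathsf g\big)=q^{-1/2}\operatorname{tr}\rho(\mathrm{Frob}_v)-q^{-11/2}(1+q+2q^2+2q^3+q^4).$$

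The last term, with its sign, is D′(0). This gives the linear coefficient of H_v. ∎

## 4. Holomorphy of the Eisenstein series

Let χ be a unitary Hecke character. Let I(s,χ) be the normalized induction of (χ|·|^s)∘ω from P(𝔸) to G(𝔸). Let E(s,f) be its Eisenstein series, the meromorphic continuation of Σ_{γ∈P(F)\G(F)} f_s(γg).

**Proposition 6.** *For every holomorphic smooth section f, the series E(s,f) is holomorphic at every real σ with 0 ≤ σ < 1/2.*

The Eisenstein series is a meromorphic family of continuous operators on smooth sections [La]. So it suffices to treat sections that are finite under a maximal compact subgroup. The case σ = 0 is Langlands' theorem that Eisenstein series induced from the discrete spectrum are holomorphic on the unitary axis [MW2, Ch. VI]. From now on fix σ with 0 < σ < 1/2.

### 4.1. Normalized operators

For a Borel subgroup B′ ⊃ T, let Φ(B′) be its set of positive roots. For a quasi-character μ of T(F)\T(𝔸), let I_{B′}(μ) be the normalized induced representation.

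Write 𝓛(η) = L(0,η) for the completed Hecke L-function, so that 𝓛(η) = ε(η)𝓛(|·|η⁻¹). The standard intertwining operator I_{B′}(μ) → I_{B″}(μ) equals r_{B″|B′}R_{B″|B′}, where

$$r_{B''|B'}(\mu)=\prod_{\beta\in\Phi(B')\setminus\Phi(B'')}c(\mu\circ\beta^\vee),\qquad c(\eta)=\frac{\mathcal L(|\cdot|\eta^{-1})}{\mathcal L(|\cdot|\eta)},$$

and R = ⊗R_v is the normalized operator. We use these standard properties [Ar, KeS].

- We have R_{B‴|B″}R_{B″|B′} = R_{B‴|B′}. The operators are compatible with induction in stages and preserve spherical vectors at almost all places.
- Let B′ and B″ be adjacent, separated by β ∈ Φ(B′), and put η = μ∘β^∨. Then R_{B″|B′,v} is holomorphic where L_v(1,η) is finite. It is invertible if L_v(1,η⁻¹) is also finite.
- In the adjacent case, if η = 1, then c(η) = −1 and R_{B″|B′}φ(g) = φ(w_β⁻¹g).

Define μ_s by

$$\mu_s\circ\beta^\vee=\chi^k|\cdot|^{ks+\langle\rho_M,\beta^\vee\rangle}\qquad(\beta\text{ of level }k),$$

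and put b(β) = kσ + ⟨ρ_M, β^∨⟩.

Let B* be the Borel subgroup whose positive roots are the roots of N and the negative roots of M. The trivial representation of M is the Langlands quotient at ρ_M. Hence R_{B*|B}(μ_s) maps I_B(μ_s) onto I(s,χ) ⊂ I_{B*}(μ_s), both locally and globally.

Let B⁺ be the Borel subgroup whose positive roots are those with b > 0, together with the roots of N with b = 0. All the operators R_{B″|B⁺} are holomorphic near μ_σ.

**Lemma 7.** *At every place v, the operator R_{B\*|B⁺,v}(μ_σ) has image I_v(σ,χ).*

*Proof.* Put η_β = μ_σ∘β^∨. Call β *singular* if L_v(1,η_β) or L_v(1,η_β⁻¹) is infinite. Crossing the wall of a nonsingular root is an isomorphism.

If v is complex, define ν ≥ 0 by χ_v(e^{iϑ}) = e^{±iνϑ}. Otherwise put ν = 0. A singular root of level k then satisfies

$$|b(\beta)|\in1+|k|\nu/2+\mathbb Z_{\ge0}.\tag{4}$$

Let Σ be the set of singular roots of N with b < 0. If Σ is empty, then R_{B|B⁺} is an isomorphism and we are done.

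Otherwise let k be the level of a root in Σ. We have b ∈ kσ + k/2 + ℤ, so (4) excludes k = 1, 2. For k = 3, 4, 5 we have b ≥ 3σ − 7/2, 4σ − 3, 5σ − 3/2 respectively. This leaves only the four triples (k,σ,ν) below.

| (k, σ, ν) | Φ₀ | Ψ | (n₁, n₂) | u |
|---|---|---|---|---|
| (3, 1/6, 0) | A₈ | A₇ | (4,4) | 0 |
| (3, 1/3, 1) | A₈ | A₇ | (4,4) | 1/2 |
| (4, 1/4, 0) | D₅+A₃ | A₃ | (1,3) | −1 |
| (5, 1/10, 0) | A₄+A₄ | A₂ | (1,2) | −1/2 |

Here Φ₀ is the system of roots of level divisible by k. By (4), it contains every singular root. It has base Δ_M ∪ {γ}, where γ is the lowest root of level k.

The subsystem Ψ is generated by a chain in this base. For k = 3, take γ and three nodes on each side. For k = 4 and k = 5, take a chain of three and two nodes respectively, starting at γ. In the four cases b(γ) = −3, −5/2, −2, −1, and b increases by one when a root of Δ_M is added. Hence Σ ⊂ Ψ. Removing γ from the chain gives blocks of sizes (n₁,n₂), and u is the mean of b over the roots of Ψ in N.

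We claim that Ψ is the root system of a Levi subgroup M′. Among simply laced systems, the only proper enlargement of A₂, A₃ or A₇ of the same rank is A₇ ⊂ E₇, of lattice index 2. This cannot occur here, because for k = 3 the lattice ℤΨ is saturated in ℤΦ₀ and [ℤΦ : ℤΦ₀] = 3. The claim follows.

The centre of M′ is a split torus. So the projection GL_n → PGL_n = M′/Z(M′), with n = n₁+n₂, lifts to M′. The group M′(F_v) is generated by its centre and the image of GL_n(F_v).

Now work in M′, intersecting each Borel subgroup with M′. The image of R_{B*|B} pulls back to a twist of the representation of GL_n(F_v) induced from

$$(\chi_v^k|\cdot|^u\circ\det)\otimes1\quad\text{on }GL_{n_1}\times GL_{n_2}.$$

Over any local field, such a representation is irreducible when |u| < 1 + |n₁−n₂|/2 [MW1, I.6.3 and I.9]. This inequality holds in all four cases.

In M′, the operator R_{B*|B⁺} factors through R_{B*|B}. It is nonzero, because the long intertwining operator from the dominant chamber B⁺ is nonzero and factors through it. So the two operators have the same image.

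It remains to pass from M′ to G. Choose a generic linear form that vanishes on Ψ and is positive on the other simple roots of Φ₀. It defines a parabolic M′N′. For B′ ∈ {B, B⁺, B*} put B′₁ = (B′ ∩ M′)N′. By induction in stages, R_{B₁*|B₁} and R_{B₁*|B₁⁺} have the same image.

Every singular root of N′ is positive for B and lies outside Σ, so it has b > 0. Therefore no singular root separates B from B₁, or B⁺ from B₁⁺. For the same reason R_{B*|B₁*} is holomorphic at μ_σ. Applying this operator shows that R_{B*|B} and R_{B*|B⁺} have the same image in G. ∎

### 4.2. Proof of Proposition 6

The series E(s,f) has cuspidal support on the Borel subgroup. So it suffices to prove that its constant term along U is holomorphic at σ [MW2, I.3.4]. For each B″ choose w_{B″} with w_{B″}Bw_{B″}⁻¹ = B″. The constant term is

$$\mathcal C_P(s)=\sum_{B''\cap M=B^*\cap M}r_{B''|B^*}(\mu_s)\,\big(R_{B''|B^*}(\mu_s)f_s\big)(w_{B''}g).\tag{5}$$

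Apply Lemma 7 on the finitely many relevant finite-dimensional isotypic spaces. Near σ we can then write f_s = R_{B*|B⁺}(μ_s)φ_s with φ_s holomorphic. Hence every vector R_{B″|B*}f_s = R_{B″|B⁺}φ_s in (5) is holomorphic at σ.

**The denominators in (5).** Fix B″ in (5). Let n_{k,i} be the number of roots of N outside Φ(B″) with level k and ⟨ρ_M, β^∨⟩ = i.

The span of the root spaces of N outside Φ(B″) is stable under the positive root vectors of M. It is therefore stable under the raising operator of the principal 𝔰𝔩₂. That operator is injective on negative weights, so n_{k,i} ≥ n_{k,i−1} for i < 1. Up to a nowhere vanishing entire factor,

$$r_{B''|B^*}(\mu_s)=\prod_{k,i}\mathcal L(\chi^k|\cdot|^{ks+i})^{\,n_{k,i}-n_{k,i-1}} .\tag{6}$$

Thus denominators occur only where kσ + i > 1, and there 𝓛 is nonzero.

**A perturbation.** The numerators in (6) can have poles, and we must show that these cancel in (5). Zeros of 𝓛 would interfere with the argument, so we first move them.

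Choose an entire function 𝓑 on the space of Hecke quasi-characters that satisfies the same functional equation as 𝓛 and is nonzero at the finitely many points |·|(μ_σ∘β^∨), β ∈ Φ. One can take

$$\mathcal B(\eta)=\mathcal B_0(\eta)+\varepsilon(\eta)\,\mathcal B_0(|\cdot|\eta^{-1})$$

for a suitable entire 𝓑₀. Fixed points of η ↦ |·|η⁻¹ cause no obstruction, because characters of order at most two have root number 1.

Replace 𝓛 by 𝓛 + t𝓑 in the definitions of c and r, leaving the operators R unchanged. Write 𝒞_P^t for the resulting sum (5). Formula (6) remains valid. So for some integer d, the function (s−σ)^d 𝒞_P^t(s) is jointly holomorphic near (s,t) = (σ,0). The Laurent coefficients of 𝒞_P^t at σ are therefore continuous in t.

It thus suffices to prove holomorphy for small t ≠ 0. Fix such a t, and use the perturbed c and r from now on. The function 𝓛 + t𝓑 has the same poles as 𝓛 and no zero at the chosen points. We still have c(η)c(η⁻¹) = 1 and c(1) = −1.

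**Cancellation.** For general μ define

$$\mathcal C_{B'}(\mu,\varphi)=\sum_{B''}r_{B''|B'}(\mu)\,\big(R_{B''|B'}(\mu)\varphi\big)(w_{B''}g),$$

where the sum is over all B″ ⊃ T. The cocycle relations give

$$\mathcal C_{B'}(\mu,\varphi)=\mathcal C_{B''}(\mu,\ r_{B''|B'}R_{B''|B'}\varphi).$$

Take a generic point of a hyperplane μ∘β^∨ = 1, and take B′, B″ adjacent along β. The third property in §4.1 and conjugation by w_β turn this identity into 𝒞_{B′} = −𝒞_{B′}. Hence 𝒞_{B′}, and with it 𝒞_{B⁺}, vanishes on that hyperplane.

For i = 0, 1 put

$$\Sigma_i=\{\beta\in\Phi(B^+):\ \mu_\sigma\circ\beta^\vee=|\cdot|^i\}.$$

For β ∈ Σ_i, define a local coordinate y_β by μ∘β^∨ = |·|^{i+y_β}. Extend φ_s to a holomorphic section near μ_σ. Near μ_σ, the only poles of the terms of 𝒞_{B⁺} are simple poles along y_β = 0 for β ∈ Σ₁. Consequently

$$\Xi(\mu)=\mathcal C_{B^+}(\mu,\varphi)\prod_{\beta\in\Sigma_1}y_\beta\Big/\prod_{\beta\in\Sigma_0}y_\beta$$

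is holomorphic near μ_σ.

Restrict Ξ to the line μ = μ_s. The roots of M in Σ₀ ∪ Σ₁ are exactly those of Δ_M ⊂ Σ₁, and their coordinates y_α vanish on this line. So only the terms with B″ ∩ M = B* ∩ M survive. For these terms write r_{B″|B⁺} = r_{B″|B*} r_{B*|B} r_{B|B⁺}. The product r_{B*|B}∏_{α∈Δ_M} y_α restricts to a nonzero constant C. We obtain

$$\Xi(\mu_s)=C\cdot r_{B|B^+}(\mu_s)\,\frac{\prod_{\Sigma_1\setminus\Delta_M}y_\beta}{\prod_{\Sigma_0}y_\beta}\cdot\mathcal C^t_P(s).\tag{7}$$

Each y_β in (7) has a simple zero at σ. By the choice of t, the factor r_{B|B⁺}(μ_s) has a pole whose order is exactly the number of roots of negative level in Σ₁. So the scalar multiplying 𝒞_P^t in (7) has order

$$\#\{\beta\text{ in }N:\ \mu_\sigma\circ\beta^\vee=|\cdot|\}-\#\{\beta\text{ in }N:\ \mu_\sigma\circ\beta^\vee=1\}.$$

Along a string the characters are χ^k|·|^{kσ+i}, with −j/2 ≤ i ≤ j/2. A string containing |·| also contains 1, unless kσ − j/2 = 1. That would force σ ≥ 1/2, by (1). So the order is at most zero, and (7) shows that 𝒞_P^t is holomorphic at σ. ∎

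## 5. Proof of Theorem 1

Let S be a finite set of places containing the archimedean places, the places where χ ramifies, and the places excluded in §3. For v ∉ S take the spherical section. For v ∈ S take the section supported on the open cell given by

$$f_{v,s}(pw_0n)=\chi_v(\omega(p))\,|\omega(p)|^{s+11/2}\,\phi_v(n),$$

where φ_v ∈ C_c^∞(N(F_v)) and ∫φ_vθ⁻¹ = 1. Consider the Fourier coefficient

$$W(s)=\int_{N(F)\backslash N(\mathbb A)}E(s,f)(n)\,\theta(n)^{-1}\,dn .$$

Unfold this for large Re s. By Lemma 4 only the open cell contributes, so W(s) is a nonzero constant times ∏_{v∉S} J_v(χ(ϖ_v)q_v^{−s}).

Put X_v = χ(ϖ_v)q_v^{−s−1/2}. Proposition 5 gives

$$Z(s):=\prod_{v\notin S}H_v(X_v)^{-1}=\text{const}\cdot W(s)\prod_{(k,j)}L^S(ks+1+j/2,\ \chi^k).$$

By Proposition 6, Z is holomorphic at every real s in (0, 1/2). It is also holomorphic at s = 0 unless χ² = 1. In that case it has at most a simple pole there, coming from the string (2,0).

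Now compare Z with the Artin L-function by setting

$$\mathcal R(s)=Z(s)\big/L^S(s+\tfrac12,\rho\otimes\chi).$$

Let p₁ and p₂ be the first two power sums of the inverse roots of H_v. These inverse roots are roots of unity, and p₁ = tr ρ(Frob_v). Therefore, uniformly for Re s > 0,

$$\log\mathcal R(s)=\sum_{v\notin S}\Delta_v\,\chi(\varpi_v)^2q_v^{-1-2s}+O(1),\qquad \Delta_v=\tfrac12\big(p_2-\operatorname{tr}\rho(\mathrm{Frob}_v^2)\big).\tag{8}$$

The Euler product for 𝓡 converges absolutely for Re s > 0, so 𝓡 is holomorphic and nonzero there. Thus L^S(s, ρ⊗χ) is holomorphic at every real s in (1/2, 1).

**The point s = 1/2.** Write C_n for the n-th cyclotomic polynomial. Then H_v is a rational quartic divisor of C₁⁴C₂²C₃C₄C₅. Up to sign, the divisors with p₁ ≥ −1 are as follows.

| H_v | C₁⁴ | C₁³C₂ | C₁²C₄ | C₁²C₃ | C₁²C₂² | C₁C₂C₄ | C₁C₂C₃ | C₅ | C₃C₄ |
|---|---|---|---|---|---|---|---|---|---|
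| p₁ | 4 | 2 | 2 | 1 | 0 | 0 | −1 | −1 | −1 |
| p₂ | 4 | 4 | 0 | 1 | 4 | 0 | 1 | −1 | −3 |

It follows that −a₋(Frob_v) ≤ Δ_v ≤ a₊(Frob_v), for the following class functions a₋ and a₊.

| cycle type of w | 1 | (2) | (2,2) | (3) | (2,3) | (4) | (5) |
|---|---|---|---|---|---|---|---|
| class size in S₅ | 1 | 10 | 15 | 20 | 20 | 30 | 24 |
| tr ρ(w) | 4 | 2 | 0 | 1 | −1 | 0 | −1 |
| tr ρ(w²) | 4 | 4 | 4 | 1 | 1 | 0 | −1 |
| a₋ | 0 | 2 | 2 | 0 | 2 | 0 | 1 |
| a₊ | 0 | 0 | 0 | 0 | 0 | 2 | 1 |

With r_v = Re χ(ϖ_v)² ∈ [−1,1], we get

$$-\Delta_vr_v\le a_-(\mathrm{Frob}_v)\frac{1+r_v}2+a_+(\mathrm{Frob}_v)\frac{1-r_v}2 .$$

Insert this into (8), for real s → 0⁺. At a cost of O(1), we may replace a₋ and a₊ by their averages over the cosets of A₅ in the Galois group. Indeed, the differences are combinations of irreducible characters of degree greater than one. By the theorems of Brauer and Hecke, the L-functions of such characters, twisted by any unitary Hecke character, are holomorphic and nonzero at 1.

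The averages of (a₋, a₊) are (9/10, 2/5) on A₅ and (1,1) on the odd coset. The averaged bound is therefore at most 9/10 when Frob_v is even and at most 1 when it is odd. Odd Frobenius elements have density at most 1/2. Hence

$$|\mathcal R(s)|^{-1}\ll s^{-19/20}\qquad(s\to0^+).$$

If χ² ≠ 1, this gives L^S(s+½, ρ⊗χ) = O(s^{−19/20}). A meromorphic function satisfying this bound has no pole at s = 0.

If χ² = 1, the bound is O(s^{−39/20}), so any pole is simple. But L(s, χ∘N_{K/F}) and L(s,χ) are then both self-dual with root number 1. Their quotient has even order at 1/2, so again there is no pole.

**Conclusion.** Replacing χ by χ|·|^{iy}, for all real y, shows that L^S(s, ρ⊗χ) is holomorphic for 1/2 ≤ Re s < 1.

For Re s ≥ 1, the denominator L(s,χ) has no zeros. Since K/F has no nontrivial abelian subextension, the numerator has a pole there only when χ is a power of |·|. That pole is cancelled by the pole of the denominator.

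The local factors of ρ⊗χ at places in S are holomorphic for Re s > 0. So the completed L-function is holomorphic for Re s ≥ 1/2. The same holds for χ⁻¹, and the functional equation shows that L(s, ρ⊗χ) is entire. ∎
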